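\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\av}{av}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Polynomial fluctuation lower bounds for random growth models in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that first- and last-passage times on $\Z^d$, $d\geq2$, fluctuate by at least $n^\kappa$ over distance $n$, where $\kappa>0$ depends only on $d$. The bound holds in every direction and needs no moment or curvature assumption, only the usual restriction on the atom at the edge of the weight distribution. In this generality the previous bound was $\sqrt{\log n}$ in the plane, and in higher dimensions the fluctuations were not known to diverge.
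\end{abstract}

\maketitle

\section{Introduction}

In first-passage percolation (FPP) and last-passage percolation (LPP), the optimal passage time across distance $n$ is expected to fluctuate like a power of $n$. The predicted planar exponent $1/3$ has been confirmed in a few solvable models. For general weights, the lower bound available in all directions is far smaller. Bates and Chatterjee \cite{BC} proved that planar FPP and LPP fluctuate by at least $\sqrt{\log n}$, and Damron, Hanson, Houdr\'e and Xu \cite{DHHX} independently did so for FPP. In dimensions three and higher, to our knowledge, it has remained open whether the variance even diverges.

This paper has two aims. The first is to develop a method that keeps the geodesic fixed and varies the weights along it. Once the geodesic and the weights off it are given, the weights on it are independent variables conditioned on upper bounds for their sums over intervals. The lattice has polynomially many vertices, so discarding the bounds that cross one point of the geodesic gains only a polynomial factor in probability. We show that this forces polynomial fluctuations. The second aim is to apply the method to FPP and LPP. In every dimension and direction, we find that each interval of length $n^\kappa$ contains the passage time with probability tending to zero. The exponent $\kappa$ does not depend on the weight distribution, but it is very small, and we do not reach the conjectured planar value.

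Section \ref{method} presents the method as a theorem about subsets of the discrete cube. Section \ref{results} defines the growth models, reviews earlier work, and states the main results. These are proved in Section \ref{proofs}.

\section{General method for polynomial lower bounds}\label{method}

\subsection{Definitions}

For a real random variable $X$ and $w\geq0$, let
\[
Q(X,w)=\sup_{a\in\mathbb R}\P(a\leq X\leq a+w).
\]
In the terminology of \cite[Definition 2.1]{BC}, $X_n$ has \emph{fluctuations of order at least} $\delta_n$ if $\limsup_n Q(X_n,c\delta_n)<1$ for some $c>0$. We will bound $Q$ by studying the following objects.

\begin{defn}
Let $N=4^K$ and $[N]=\{1,\dots,N\}$. An \emph{interval system} consists of \emph{gaps} $a_1,\dots,a_N\geq1$ and a \emph{bound} $D_E\in[0,\infty]$ for each interval $E\subset[N]$. The \emph{slack} of $E$ at $\eta\in\{0,1\}^N$ is $D_E-\sum_{l\in E}a_l\eta_l$. Let $U$ be the set of $\eta$ at which every slack is nonnegative. Write $U_x^-$ and $U_x^+$ for its projections on the coordinates $l\leq x$ and $l>x$. The system is \emph{$H$-tame} if
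\begin{equation}\label{tame}
|U_x^-|\,|U_x^+|\leq N^H|U|\qquad\text{for all }x\in[N].
\end{equation}
\end{defn}

The set $U$ is nonempty and is a down-set: changing a one to a zero never leads out of it. We will cover much of $U$ by long increasing chains, along which $\sum a_l\eta_l$ cannot stay in a short interval. This use of chains goes back to the Sperner argument of Erd\H{o}s \cite{Erdos}. Sperner's theorem was applied to FPP in \cite{DHHX}.

\subsection{Choice of chains}

Split $[N]$ into consecutive intervals of length $4^k$. These are the \emph{blocks of level $k$}, and $\cB_k$ is their collection. We write $\av$ for an arithmetic mean. A block $J$ of positive level has children $J_1,J_2,J_3,J_4$, numbered from left to right. Call $J_1,J_3$ \emph{partners}, and likewise $J_2,J_4$. The partner of $I$ is denoted $I'$. Let $\hat I$ be the union of $I$ and the adjacent blocks of the same level, so that $I'\cap\hat I=\varnothing$.

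Every block of positive level picks one of its children uniformly at random as its \emph{leader}. In this section, $\P$ refers to these independent picks together with an independent uniform element $\eta$ of $U$.

An interval is \emph{inner} if it contains neither $1$ nor $N$. Let $V_I\supset U$ be the set of configurations at which all inner intervals $E\subset\hat I$ have nonnegative slack. We partition $V_I$ into \emph{chains}, that is, sequences in which each term comes from the previous one by changing a zero in $I$ to a one. Let $p_I$ and $q_I$ be the numbers of terms before and after $\eta$ in its chain. The construction is local: $p_I$, $q_I$ and the ordered list of sites changed along the chain depend only on $\eta|_{\hat I}$, the picks inside $I$, the gaps, and the inner bounds.

For $I=\{l\}$, two elements of $V_I$ share a chain if they differ only at $l$. Now let $J$ have leader $I$. By locality, $V_I\cap V_{I'}$ is partitioned into products of an $I$-chain and an $I'$-chain. Identify such a product with $\{0,\dots,s\}\times\{0,\dots,s'\}$. As in de Bruijn, Tengbergen and Kruyswijk \cite{BTK}, partition it into the hooks
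\[
(0,i),(1,i),\dots,(s-i,i),(s-i,i+1),\dots,(s-i,s'),\qquad 0\leq i\leq s\wedge s'.
\]
The down-set $V_J\subset V_I\cap V_{I'}$ meets each hook in an initial segment. These segments are the chains of $J$, and locality is preserved. The configuration $\eta$ lies on hook number $p_{I'}\wedge q_I$, so
\begin{equation}\label{rec}
p_J=p_I+(p_{I'}-q_I)_+\qquad\text{when $I$ is the leader of $J$.}
\end{equation}

The part of the $I$-chain through $\eta$ that lies in $U$ is an initial segment, called the \emph{line} of $I$. Let $\ell_I$ be its cardinality, and let $g_I=\ell_I-1-p_I$ count its terms after $\eta$. Two facts will be used repeatedly:
\begin{gather}
\text{given the picks and the line, each of $p_I,g_I$ is uniform on $\{0,\dots,\ell_I-1\}$;}\label{unif}\\
\text{$g_I$ is at most the slack of any interval containing $I$.}\label{gup}
\end{gather}

\subsection{The general method}

\begin{thm}\label{main1d}
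For every $H\geq1$ there is $\kappa_0\in(0,1)$ with the following property. For every $\rho\in(0,1)$ there are $\eps,\delta>0$ and $K_0$ such that
\[
\P(p_{[N]}\geq N^{\kappa_0})\geq\tfrac12
\]
in any $H$-tame interval system satisfying these conditions: $K\geq K_0$; all gaps are at most $1+\eps$; and, with probability at least $1-\delta$, every block of level $\lfloor K/4\rfloor$ has a fraction at least $\rho$ of ones.
\end{thm}

Here is the idea. Suppose that the positions $p_I$ stop growing over a range of levels. Then the lines inside a block are cut off only by bounds that cover the whole block, so the positions are spread like a uniform point of a simplex. This makes the number of ways to complete a prefix of $\eta$ vary by a large factor across the block. Tameness allows such variation at only a small proportion of levels.

We start with this last assertion. Let $W_x(\eta)$ be the number of elements of $U$ that agree with $\eta$ on $[x]$, and put
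\[
Z_x=\log\frac{W_x(\eta)}{|U_x^+|}\leq0,\qquad Z_I=\max_{x\in I}Z_x.
\]
The next argument is of the kind introduced by Dekking and Host \cite{DH}.

\begin{lemma}\label{budget}
In an $H$-tame system, $\displaystyle\sum_{k=1}^K\av_{J\in\cB_k}\E|Z_{J_1}-Z_{J_3}|\leq4H\log N$.
\end{lemma}

\begin{proof}
We have $\E e^{-Z_x}=|U_x^-||U_x^+|/|U|$, so $\E Z_x\geq-H\log N$ by Jensen's inequality. Also
\[
Z_J\geq\tfrac14\big(Z_{J_2}+Z_{J_4}+2\max(Z_{J_1},Z_{J_3})\big)=\tfrac14\sum_{i=1}^4Z_{J_i}+\tfrac14|Z_{J_1}-Z_{J_3}|.
\]
Take expectations, average over $\cB_k$, sum over $k$, and use $Z_{[N]}\leq0$.
\end{proof}

We also need two facts about the simplex $\Sigma_m(t)=\{z\in\Z_+^m:|z|\leq t\}$, where $|z|=\sum_i z_i$.

\begin{lemma}\label{simplex}
\emph{(a)} For each $m$ there is $\phi_m>0$ with the following property. Let $\Psi\subset\Sigma_m(t)$ be nonempty. Suppose that for all but a fraction $\phi_m$ of the points of $\Psi$, the $m$ coordinate lines of $\Sigma_m(t)$ through the point lie in $\Psi$. Then $|\Psi|\geq\frac12|\Sigma_m(t)|$.

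\emph{(b)} Let $t,w>0$, and suppose $A\subset\Z_+^M$ contains no pair $z\leq z'$ with $|z'|-|z|\geq w$. Then the first $M$ coordinates of a uniform point of $\Sigma_{2M}(t)$ lie in $A$ with probability at most $4(w+1)\sqrt M/t$.
\end{lemma}

\begin{proof}
(a) We may take $t$ to be an integer. A \emph{sweep} resamples the coordinates in order, each uniformly among the values that keep the point in $\Sigma_m(t)$. From any starting point, one sweep ends in the box $R=\{0,\dots,\lfloor t/m\rfloor\}^m$ with probability at least $m^{-m}$. From $R$, one sweep reaches any given point of $R$ with probability at least $(t+1)^{-m}\geq m^{-m}/|R|$. By Doeblin's argument, after $2i$ sweeps the law is within $(1-m^{-2m})^i$ of uniform in total variation. Choose $i$ to make this at most $1/4$.

Start from a uniform point of $\Psi$, and couple with the stationary process that resamples within $\Psi$. The two agree for $2i$ sweeps with probability at least $1-2im\phi_m$. Thus $|\Psi|/|\Sigma_m(t)|\geq3/4-2im\phi_m$, and $\phi_m=1/(8im)$ works.

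(b) Put $b=\lfloor t\rfloor$. The sum of the first $M$ coordinates equals $u$ with probability
\[
\frac{\binom{u+M-1}{M-1}\binom{b-u+M}{M}}{\binom{b+2M}{2M}}
=\int_0^1\binom bu s^u(1-s)^{b-u}\,M\binom{2M}Ms^{M-1}(1-s)^M\,ds\leq\frac{4\sqrt M}{b+1},
\]
because $M\binom{2M}Ms^{M-1}(1-s)^M\leq4\sqrt M$. Given $u$, these coordinates are uniform on $\{z\in\Z_+^M:|z|=u\}$. This is also the law of the vector of counts after $u$ draws from a P\'olya urn started with one ball of each of $M$ colors. That vector increases with $u$, so it visits $A$ at most $w+1$ times. Summing over $u$ gives the bound.
\end{proof}

Next we measure how much growth takes place inside a block. Fix an integer $L\geq1$. Let $\sigma_I$ be the minimum of $L$ and the slacks of all intervals containing $I$. Set
\[
f_I=\P(p_I\geq1\mid\eta),\qquad
\Gamma_I=\log\frac{1+\min\{p_I+(p_{I'}-q_I)_+,\,2L\}}{1+\min\{p_I,\,2L\}}.
\]
Given $\rho$, $j$ and $J\in\cB_{k+j}$, define
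\[
\Delta_J=\sum_{I\in\cB_k,\ I\subset J}\Big(\P(f_I<\rho)+\E\log\frac{1+\sigma_J}{1+\sigma_I}+\E\Gamma_I\Big).
\]
All the logarithms here are nonnegative.

\begin{lemma}\label{window}
For $\rho,\theta\in(0,1)$ and $h\geq1$, there are $j,L_0\in\mathbb N$ and $\eps,\Delta>0$ for which the following holds. Suppose that all gaps are at most $1+\eps$, that $L\geq L_0$, and that $J\in\cB_{k+j}$ is inner with $\Delta_J\leq\Delta$. Then
\[
\av_{I\in\cB_k,\ I\subset J}\P(p_I<L^{1/3})\leq\P(|Z_{J_1}-Z_{J_3}|\geq h)+\theta.
\]
\end{lemma}

\begin{proof}
Put $c_\rho=\frac12e^{-8-24/\rho}$. Choose $\lambda\geq24/\rho$, and then $j$, so large that $M=4^{j-2}/2\geq\lambda$ and
\begin{equation}\label{consts}
\frac{16e^{2h}}{\lambda\rho}+\frac4{\rho M}+\frac{8\lambda}{c_\rho\sqrt M}+\frac8{4^j}\leq\frac\theta2.
\end{equation}
Let $\eps=1/M$ and $m=2M$. With these constants fixed, $o(1)$ denotes a quantity that tends to zero as $\Delta\to0$ and $L\to\infty$, uniformly in everything else.

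Call a level-$k$ block in $J$ \emph{central} unless it is among the first four or the last four. If $I$ is central, then so is $I'$, and $\hat I\subset J$.

\medskip
\textbf{Step 1: lines use almost all the slack.} We claim that for each central $I$, with probability $1-o(1)$,
\begin{equation}\label{star}
\ell_I>L\qquad\text{or}\qquad g_I\geq(1-2\eps)\sigma_J-2.
\end{equation}
By Markov's inequality, with probability $1-o(1)$ every level-$k$ block $I\subset J$ has $1+\sigma_I\geq(1-\eps)(1+\sigma_J)$. Call this event $\mathcal H$.

Suppose $I$ is central and $g_I<q_I$. The first term of the chain beyond the line is in $V_I\setminus U$. Since $J$ is inner, this term violates the bound of an interval that meets $I$ and is not contained in $\hat I$. That interval contains a level-$k$ block $\tilde I$ adjacent to $I$, so $\sigma_{\tilde I}<(1+\eps)(g_I+1)$. Consequently,
\begin{equation}\label{dich}
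\text{on $\mathcal H$,}\qquad g_I<q_I\quad\Longrightarrow\quad g_I\geq(1-2\eps)\sigma_J-2.
\end{equation}
It remains to prove that the event $\mathcal X_I=\{g_I=q_I,\ \ell_I\leq L\}$ has probability $o(1)$.

First, for each fixed $t\in(0,1)$,
\begin{equation}\label{grow}
\P(\mathcal X_I,\ p_{I'}\geq t\ell_I)=o(1).
\end{equation}
Indeed, this event is determined by the picks and the line of $I$. Given these, \eqref{unif} shows that $q_I=g_I<t\ell_I/2$ with probability at least $t/2$. In that case $\Gamma_I\geq\log(1+t/2)$. Since $\E\Gamma_I\leq\Delta$, we obtain \eqref{grow}.

Fix $\tau\in(0,1/10)$. Given $\eta$ and the picks inside $I$, the event $p_{I'}\geq1$ has probability $f_{I'}$. Therefore
\[
\P(\mathcal X_I,\ \ell_I\leq\tau^{-3})\leq\P(f_{I'}<\rho)+\rho^{-1}\P(\mathcal X_I,\ p_{I'}\geq\tau^3\ell_I)=o(1).
\]
By \eqref{unif}, outside an event of probability $8\tau$, both $I$ and $I'$ satisfy the implication
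\[
\ell\geq1/\tau\quad\Longrightarrow\quad\min(p,g)\geq\tau\ell.
\]
Assume this, together with $\mathcal H$, $\mathcal X_I$ and $\ell_I>\tau^{-3}$. Then $\sigma_J\geq g_I\geq\tau\ell_I$ by \eqref{gup}. If $\ell_{I'}\geq\tau\ell_I/2$, then $p_{I'}\geq\tau^2\ell_I/2$. Otherwise \eqref{dich} forces $g_{I'}=q_{I'}$, so $\mathcal X_{I'}$ occurs and $p_I\geq\tau\ell_{I'}$. Both alternatives have probability $o(1)$ by \eqref{grow}. Hence $\P(\mathcal X_I)\leq8\tau+o(1)$. As $\tau$ is arbitrary, the claim follows.

\medskip
\textbf{Step 2: fibers fill a fixed proportion of a simplex.} Let $I^1,\dots,I^M$ be the second children of the first $M$ blocks of level $k+1$ in $J_2$. Define $I^{M+1},\dots,I^m$ in the same way in $J_4$. These blocks are central, and $\hat I^i\cap I^{i'}=\varnothing$ for $i\neq i'$.

Given the picks, $U$ is partitioned into \emph{fibers}, its intersections with products of chains of these $m$ blocks. In the coordinates $z_i=p_{I^i}$, a fiber is a down-set $\Phi\subset\Z_+^m$, and conditionally on the fiber $z$ is uniform. Let $b\in[0,\infty]$ be the least slack, at $z=0$, of an interval containing $J$. Then $\Phi\subset\Sigma_m(b)$. We claim that
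\begin{equation}\label{full}
\P\big(\rho M/2\leq b<L,\ |\Phi|<c_\rho|\Sigma_m(b)|\big)=o(1).
\end{equation}

Consider a fiber with $\rho M/2\leq b<L$, and let $b'=\lfloor(1-2\eps)b\rfloor-2$. Then $b'\geq b/2$. On this fiber $\ell_{I^i}\leq L$ and $\sigma_J\geq b-(1+\eps)|z|$. So wherever \eqref{star} holds for $I^i$, we have $|z|+g_{I^i}\geq b'$.

Let $\phi$ be the fraction of points of $\Phi$ at which \eqref{star} fails for some $I^i$, and put $\Psi=\Phi\cap\Sigma_m(b')$. The map $z\mapsto\lfloor z/2\rfloor$ sends $\Phi$ into $\Psi$ and is at most $2^m$-to-one. Thus Lemma \ref{simplex}(a) applies to $\Psi\subset\Sigma_m(b')$ whenever $2^m\phi\leq\phi_m$. By Step 1 and Markov's inequality, the latter inequality fails with probability $o(1)$. Finally,
\[
\frac{|\Sigma_m(b)|}{|\Sigma_m(b')|}=\prod_{i=1}^m\frac{\lfloor b\rfloor+i}{b'+i}\leq\exp\Big(\frac{m(2\eps b+3)}{b/2}\Big)\leq e^{8+24/\rho},
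\]
which proves \eqref{full}. Note that $c_\rho$ does not depend on $M$.

\medskip
\textbf{Step 3: large slack is unlikely, even given a prefix.} Put $u=z_1+\dots+z_M\leq b$. Given $\eta$, the events $\{z_i\geq1\}$ are independent with probabilities $f_{I^i}$. Chebyshev's inequality gives
\[
\P(u<\rho M/2)\leq\frac4{\rho M}+o(1).
\]
Let $\mathcal S=\{\rho M/2\leq u<L,\ \sigma_J\geq\lambda u/M\}$. On $\mathcal S$, at least half of the indices $i\leq M$ have $z_i\leq2u/M$. If \eqref{star} holds for such an index, then $\ell_{I^i}\geq\lambda u/(2M)$. It follows that $\ell_{I^i}\geq\lambda\rho/4$ and $z_i\leq4\ell_{I^i}/\lambda$. For a given $i$, these last two inequalities hold together with probability at most $8/(\lambda\rho)$, by \eqref{unif}. Markov's inequality yields
\[
\P(\mathcal S)\leq\frac{16}{\lambda\rho}+o(1).
\]

Let $\mathcal F_x$ be generated by the picks and $\eta_1,\dots,\eta_x$. By locality, $u$ is $\mathcal F_x$-measurable for $x\in J_3$. Call $\eta$ \emph{steep} if $\rho M/2\leq u<L$ and $\P(\mathcal S\mid\mathcal F_x)\leq e^{-2h}$ for every $x\in J_3$. By Doob's maximal inequality,
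\begin{equation}\label{steep}
\P(b<L,\ \eta\text{ is not steep})\leq\frac4{\rho M}+\frac{16e^{2h}}{\lambda\rho}+o(1).
\end{equation}

\medskip
\textbf{Step 4: small slack makes $Z$ oscillate.} Fix the picks and a fiber with $\rho M/2\leq b<L$. On this fiber $Z_{J_1}$ is constant, while $Z_{J_3}$ and steepness depend only on $(z_1,\dots,z_M)$. Let $A\subset\Z_+^M$ be the set of values of this vector at steep points with $|Z_{J_1}-Z_{J_3}|<h$.

Suppose that $v\leq v'$ are elements of $A$ with $|v'|-|v|\geq\lambda b/M$. Let $\eta,\eta'$ be corresponding points of the fiber, and let $x\in J_3$. Every suffix that completes $\eta'|_{[x]}$ to an element of $U$ also completes $\eta|_{[x]}$. In the latter completion, each interval containing $J$ has slack at least $|v'|-|v|\geq\lambda|v|/M$. Since $\lambda|v|/M\leq L$, that completion belongs to $\mathcal S$. Hence
\[
\frac{W_x(\eta')}{W_x(\eta)}\leq\P(\mathcal S\mid\mathcal F_x)(\eta)\leq e^{-2h}.
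\]
This holds for all $x\in J_3$, so $Z_{J_3}(\eta')\leq Z_{J_3}(\eta)-2h$, contradicting the definition of $A$.

Thus Lemma \ref{simplex}(b) applies with $t=b$ and $w=\lambda b/M$. If $|\Phi|\geq c_\rho|\Sigma_m(b)|$, it bounds the conditional probability that $(z_1,\dots,z_M)\in A$ by $8\lambda/(c_\rho\sqrt M)$. A steep point has $b\geq\rho M/2$, so \eqref{full} and \eqref{steep} give
\begin{equation}\label{bsmall}
\P(b<L)\leq\P(|Z_{J_1}-Z_{J_3}|\geq h)+\frac{16e^{2h}}{\lambda\rho}+\frac4{\rho M}+\frac{8\lambda}{c_\rho\sqrt M}+o(1).
\end{equation}

\medskip
\textbf{Step 5: large slack gives large positions.} If $b\geq L\geq4$ and $\sigma_J<\sqrt L$, then $|z|\geq L/4$. Some $i$ then has $\ell_{I^i}\geq L/(4m)$ and, by \eqref{gup}, $g_{I^i}<\sqrt L$. By \eqref{unif}, this has probability $o(1)$.

If instead $\sigma_J\geq\sqrt L$ and \eqref{star} holds for $I$, then $\ell_I\geq\sqrt L/2$ once $L$ is large. Moreover $\P(\ell_I\geq\sqrt L/2,\ p_I<L^{1/3})=o(1)$. Therefore every central $I$ satisfies
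\[
\P(p_I<L^{1/3})\leq\P(b<L)+o(1).
\]
Only eight of the $4^j$ blocks are not central, so \eqref{consts} and \eqref{bsmall} finish the proof.
\end{proof}

\begin{lemma}\label{levels}
For $H\geq1$ and $\rho,\theta\in(0,1)$, there are $\eps,\delta,\kappa_0\in(0,1)$ and $K_0$ for which the following holds. Take an $H$-tame system with $K\geq K_0$ and gaps at most $1+\eps$. Let $k_0=\lfloor K/4\rfloor$ and $k_1\in\{k_0,2k_0\}$. If $\av_{I\in\cB_k}\P(f_I<\rho)\leq\delta$ for all $k\geq k_1$, then
\[
\av_{I\in\cB_k}\P(p_I<N^{\kappa_0})\leq\theta\qquad\text{for all }k\geq k_1+k_0.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{window} with parameters $\rho$, $\theta/4$ and $h=112H/\theta$, and take $L=\lceil N^{3\kappa_0}\rceil$. Choose $k$ uniformly from $\{k_1,\dots,k_1+k_0-1\}$, and then $J$ uniformly from $\cB_{k+j}$. For large $K$ we have $\log N\leq7k_0$. By Lemma \ref{budget}, the mean of $\P(|Z_{J_1}-Z_{J_3}|\geq h)$ over $(k,J)$ is at most $28H/h=\theta/4$.

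The sequences
\[
\av_{I\in\cB_k}\E\log(1+\sigma_I)\qquad\text{and}\qquad\av_{I\in\cB_k}\E\log(1+p_I\wedge2L)
\]
are nondecreasing in $k$ and take values in $[0,\log(1+2L)]$. By \eqref{rec}, the increment of the second from $k$ to $k+1$ is $\av_{I\in\cB_k}\E\Gamma_I$. Telescoping shows that the mean of $\Delta_J$ is at most
\[
4^j\Big(\delta+\frac{(j+1)\log(1+2L)}{k_0}\Big)\leq4^j\Big(\delta+(j+1)\Big(21\kappa_0+\frac2{k_0}\Big)\Big).
\]
Take $\delta,\kappa_0$ small and then $K_0$ large. Then $L\geq L_0$, and with probability at least $1-\theta/2$ the block $J$ is inner and has $\Delta_J\leq\Delta$. Lemma \ref{window} now shows that $\av_{I\in\cB_k}\P(p_I<N^{\kappa_0})$, averaged over the chosen range of $k$, is at most $\theta$. By \eqref{rec}, this quantity is nonincreasing in $k$, which gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1d}]
We use Lemma \ref{levels} twice, so that the exponent will not depend on $\rho$. Let $\eps_2,\delta_2,\kappa_0$ be its constants for the parameters $(H,\frac12,\frac12)$. Let $\eps_1,\delta$ be its constants for $(H,\rho,\delta_2/2)$, and put $\eps=\eps_1\wedge\eps_2$.

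Following leaders downward from $I$ reaches a uniform site $l\in I$, independent of $\eta$, and $p_I\geq\eta_l$ by \eqref{rec}. So $f_I$ is at least the fraction of ones in $I$, and the lemma applies with $k_1=k_0$. It gives, for $k\geq2k_0$,
\[
\av_{I\in\cB_k}\P(f_I<\tfrac12)\leq2\av_{I\in\cB_k}\P(p_I=0)\leq\delta_2.
\]
Now apply the lemma with parameters $(H,\frac12,\frac12)$ and $k_1=2k_0$, and take $k=K$.
\end{proof}

\section{Random growth models: definitions, background, and results}\label{results}

\subsection{First-passage percolation}

Give the edges of $\Z^d$, $d\geq2$, i.i.d.\ weights $X_e\in[0,\infty)$. The passage time $T(\pi)$ of a path is the sum of its weights, and $T(x,y)$ is the infimum of $T(\pi)$ over paths from $x$ to $y$. A minimizing self-avoiding path is a \emph{geodesic}. See \cite{ADH} for a survey.

Let $s=\operatorname{ess\,inf}X_e$, and let $p_c$ and $\vec p_c$ be the critical values of undirected and directed bond percolation on $\Z^d$. We impose only the condition of van den Berg and Kesten \cite{vdBK}:
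\begin{equation}\label{useful}
\P(X_e=s)<p_c\quad\text{if }s=0,\qquad\P(X_e=s)<\vec p_c\quad\text{if }s>0.
\end{equation}

In the plane, Newman and Piza \cite{NP} proved a variance lower bound of order $\log n$. Fluctuations of order at least $\sqrt{\log n}$ were obtained by Pemantle and Peres \cite{PP} for exponential weights, by Chatterjee \cite{Ch} for a class of smooth densities, and in \cite{BC,DHHX} for general weights. For absolutely continuous weights, Elboim \cite{El} proved $Q(T(0,y),1)\leq C/\sqrt{\log\|y\|_1}$. For $d\geq3$, the known variance lower bound is the constant one of Kesten \cite{K93}.

\begin{thm}\label{fpp}
For each $d\geq2$ there is $\kappa=\kappa(d)>0$ such that, for every weight distribution satisfying \eqref{useful},
\[
Q\big(T(0,y),\|y\|_1^\kappa\big)\longrightarrow0\qquad\text{as }\|y\|_1\to\infty.
\]
If also $\E X_e^2<\infty$, the left side is at most $C\|y\|_1^{-\kappa}$, where $C$ does not depend on $y$.
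\end{thm}

In particular, if $\|y_n\|_1\geq n$, then $T(0,y_n)$ has fluctuations of order at least $n^\kappa$. For $d=2$, the hypotheses of Theorems 3.1 and 3.3 of \cite{BC} each imply \eqref{useful}.

\begin{remark}
Condition \eqref{useful} cannot be dropped. In the plane, if the atom at $s$ exceeds the stated threshold, the fluctuations are bounded in at least some directions; see \cite[Remarks 3.2 and 3.4]{BC}. If $\P(X_e=0)=p_c$, they can be of order exactly $\sqrt{\log n}$ \cite{KZ}.
\end{remark}

\begin{remark}
In planar directions where the limit shape is curved, and under a moment condition, the exponent $1/8-\delta$ is known for every $\delta>0$ \cite{NP,Ch,BC}. Theorem \ref{fpp} does not improve that exponent, nor does it approach $1/3$. Strict convexity of the planar shape for exponential weights was recently announced \cite{OAI}, but strict convexity alone is weaker than curvature. Spece \cite{Sp} reports an unrefereed draft claiming curvature for planar laws with an exponential moment. We have not examined that draft, and nothing here depends on either announcement.
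\end{remark}

We record the consequences for the variance and the growing ball. Let $B(t)$ be the union of the cubes $y+[0,1)^d$ with $T(0,y)\leq t$. When the shape theorem holds with limit shape $\mathsf B$, let $\chi'$ be the infimum of those $\nu$ for which, almost surely, $(t-t^\nu)\mathsf B\subset B(t)\subset(t+t^\nu)\mathsf B$ for all large $t$.

\begin{cor}\label{cor}
Assume \eqref{useful}. Then $\Var T(0,y)\geq\frac18\|y\|_1^{2\kappa}$ for all large $\|y\|_1$, the variance being possibly infinite. When the shape theorem holds, $\chi'\geq\kappa$.
\end{cor}

\subsection{Last-passage percolation}

Now give the vertices of $\Z_+^d$ i.i.d.\ real weights $X_v$. Let $T(0,y)$ be the maximum of $\sum_{i\geq1}X_{v_i}$ over paths $(v_i)_{i\geq0}$ from $0$ to $y$ whose steps are standard basis vectors. Put $S=\operatorname{ess\,sup}X_v\in(-\infty,\infty]$, and assume
\begin{equation}\label{lppcond}
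\P(X_v=S)<\vec p_{c,\mathrm{site}},
\end{equation}
the critical value of directed site percolation on $\Z^d$.

For $d=2$, Johansson \cite{Jo} found fluctuations of order $n^{1/3}$ for geometric and exponential weights. Under \eqref{lppcond} alone, the planar lower bound is $\sqrt{\log n}$ \cite[Theorem 3.8]{BC}.

\begin{thm}\label{lpp}
Let $d\geq2$, let $\kappa$ be as in Theorem \ref{fpp}, and assume \eqref{lppcond}. There is $C<\infty$ such that $Q(T(0,y),\|y\|_1^\kappa)\leq C\|y\|_1^{-\kappa}$ for every nonzero $y\in\Z_+^d$.
\end{thm}

The bound of \cite{BC} for directed polymers is not improved here. Our argument uses optimality of the path, and some such restriction is necessary: high-temperature polymers in dimensions $1+3$ and above have bounded free energy fluctuations \cite{Co}.

\section{Proofs of main results}\label{proofs}

Write $n=\|y\|_1$, which we may assume is large. The constants $c,C$ may depend on $d$ and the weight distribution, and may change from line to line. Both theorems are proved in two parts. Part 1 finds many places on the geodesic where an independent copy of the weight would be better; this comparison is borrowed from \cite{BC}. Part 2 builds tame interval systems on the geodesic and applies Theorem \ref{main1d}.

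\subsection{Proof of Theorem \ref{fpp}}

We need three results from the literature, all valid under \eqref{useful} with no moment assumption.
\begin{itemize}
\item[(i)] The probability that some self-avoiding path from $0$ has at least $k$ edges and passage time less than $ck$ is at most $Ce^{-ck}$ (Kesten \cite[Proposition 5.8]{K86}).
\item[(ii)] $T(0,k\mathbf e_1)/k$ converges in probability to a finite constant $\mu$ (see Cerf and Th\'eret \cite[Theorem 4]{CT}).
\item[(iii)] If $\P(X_e\in A)>0$, then with probability at least $1-Ce^{-cn}$, every geodesic from $0$ to $y$ has at least $cn$ edges with weight in $A$. Here the constants depend on $A$ (Jacquet \cite[Theorem 1.5]{Ja}, applied to a one-edge pattern).
\end{itemize}

Let $\alpha_e\leq\beta_e$ be the order statistics of two independent weights, and let $\eta_e$ be a fair $\{0,1\}$-valued coin. Let $\xi_e$ be uniform on $(0,1)$. All of these are independent, and independent over edges. Realize the weights as
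\[
X_e=\alpha_e+\eta_e(\beta_e-\alpha_e),
\]
a Bernoulli decomposition in the sense of \cite{AGKW}. Then $X'_e=\alpha_e+\beta_e-X_e$ is an independent copy of $X_e$.

Define the \emph{cost} of a path $\pi$ to be the pair $(T(\pi),\sum_{e\in\pi}\xi_e)$, ordered lexicographically. By (i), almost surely each pair of vertices $v,v'$ is joined by a unique self-avoiding path $\gamma(v,v')$ of least cost. Put $\gamma=\gamma(0,y)$.

\medskip
\textbf{Part 1.} Choose $0<b_0<b_1$ so that $A=[s+2b_0,s+b_1]$ has positive probability. For constants $0<c_0<C_0$, let $\cE$ be the event that $\gamma$ has at most $C_0n$ edges, of which at least $c_0n$ satisfy
\begin{equation}\label{costly}
\eta_e=1,\qquad\beta_e-\alpha_e\in[b_0,b_1].
\end{equation}
We claim that the constants can be chosen so that $\P(\cE^c)\to0$, with $\P(\cE^c)\leq C/n$ if $\E X_e^2<\infty$.

By (ii) and the triangle inequality along the coordinate directions, $\P(T(0,y)>d(\mu+1)n)\to0$. If $\E X_e^2<\infty$, Chebyshev's inequality along a fixed path gives $\P(T(0,y)>Cn)\leq C/n$. In either case (i) bounds the length of $\gamma$.

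Next, \eqref{costly} holds whenever $X_e\in A$ and $X'_e\leq s+b_0$. The latter events have positive probability and are independent of one another and of $(X,\xi)$, which determines $\gamma$. The claim follows from (iii) and a binomial tail bound.

\medskip
\textbf{Part 2.} Put $H=2d+4$ and $\rho=c_0/(6C_0)$. Take $\kappa_0,\eps,\delta$ from Theorem \ref{main1d}, noting that $\kappa_0$ depends only on $d$. We will prove that
\begin{equation}\label{goal}
Q(T(0,y),w)\leq\P(\cE^c)+C(1+w)n^{-\kappa_0/2}\qquad\text{for all }w\geq0.
\end{equation}
The theorem then follows with $\kappa=\kappa_0/4$.

\smallskip
\emph{Selecting segments.} Let $N=4^K$ be the largest power of $4$ not exceeding $\sqrt n$, and let $r=4^{\lfloor K/4\rfloor}$. Cover $[b_0,b_1]$ by the \emph{bins} $[b_0(1+\eps)^{i-1},b_0(1+\eps)^i)$, $1\leq i\leq B$, where $B$ is a constant. For a self-avoiding path $\pi$ from $0$ to $y$ and a bin $i$, proceed as follows.
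\begin{enumerate}
\item List in order the edges of $\pi$ with $\beta_e-\alpha_e$ in the bin. Cut the list into \emph{groups} of $2r$ edges, discarding the remainder.
\item Split each group into $r$ consecutive pairs. Using fresh fair coins, declare one edge of each pair \emph{hidden} and the other \emph{visible}.
\item Keep a group if at least $2\rho r$ of its visible edges have $\eta_e=1$.
\item List the hidden edges of the kept groups. Cut this list into \emph{segments} of $N$ edges, discarding the remainder.
\end{enumerate}
For fixed $\pi$, this procedure never looks at the coins $\eta_e$ of hidden edges. The blocks of level $\lfloor K/4\rfloor$ in a segment are the hidden halves of kept groups.

Apply the procedure to $\gamma$. Call a group \emph{balanced} if its numbers of hidden and visible ones differ by at most $\rho r$. By Hoeffding's inequality,
\begin{equation}\label{balanced}
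\P(|\gamma|\leq C_0n,\text{ some group is unbalanced})\leq Cne^{-\rho^2r/2}.
\end{equation}
A balanced group that is kept has at least $\rho r$ hidden ones. A balanced group with at least $6\rho r$ ones is kept.

On $\cE$, the groups with fewer than $6\rho r$ ones contain at most $c_0n/2$ ones in total, and fewer than $2rB$ edges are discarded in (1). So if all groups are balanced, the kept groups contain at least $c_0n/3$ edges. Some bin then yields at least
\[
R=\lfloor c_0n/(6BN)\rfloor\geq c\sqrt n
\]
segments. Let $\cE_i$ be the event that $|\gamma|\leq C_0n$ and bin $i$ yields at least $R$ segments. To prove \eqref{goal}, it suffices to show that for each $i$ and each interval $\mathcal W$ of length $w$,
\begin{equation}\label{goal2}
\P(\cE_i,\ T(0,y)\in\mathcal W)\leq C(1+w)n^{-\kappa_0/2}.
\end{equation}

Fix $i$ and work on $\cE_i$. Let $\cG$ record $\gamma$, its first $R$ segments, and all variables except the coins $\eta_e$ on those segments. Let $\cG_t$ record in addition the coins on all of these segments but the $t$-th. Given $\cG_t$, the coins on segment $t$ are uniform on the set $U_t$ of values for which the given path has least cost.

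\smallskip
\emph{Each $U_t$ comes from an interval system.} A \emph{detour} of $\pi$ is a path between two distinct vertices of $\pi$ that uses no edge of $\pi$. The path $\pi$ has least cost if and only if each of its subpaths costs less than every detour with the same endpoints. Necessity follows by substitution and loop erasure. For sufficiency, any other self-avoiding path from $0$ to $y$ splits into edges of $\pi$ and at least one detour, and the subpaths of $\pi$ spanned by these pieces cover $\pi$.

Number the edges of segment $t$ by $1,\dots,N$, and let $a_l\in[1,1+\eps]$ be the value of $\beta_e-\alpha_e$ divided by the lower end of the bin. A subpath meets the segment in an interval $E$, possibly empty. Detour costs do not involve coins on $\pi$. Hence the conditions associated with a nonempty $E$ say that $\sum_{l\in E}a_l\eta_l\leq D_E$, where $D_E$ is the largest permitted value of this sum. The conditions with $E$ empty hold automatically when $U_t\neq\varnothing$.

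If $E$ is inner, the corresponding subpaths contain no edge of another segment. Thus the inner bounds are $\cG$-measurable.

\smallskip
\emph{The systems are usually tame.} Fix $t$ and $x\in[N]$. For a fixed path $\pi$ with at most $C_0n$ edges and at least $R$ segments, define $U=U_t$ as above, whether or not $\pi=\gamma$. Given all variables other than the coins on segment $t$, the event $\gamma=\pi$ has probability $|U|/2^N$. Multiplying this by $|U_x^-||U_x^+|/|U|$ gives the conditional probability of the event
\[
\mathcal C_\pi=\{\text{the first $x$ coins lie in $U_x^-$, and the remaining coins lie in $U_x^+$}\}.
\]
We take $\mathcal C_\pi$ to be empty if $\pi$ has too few segments.

Suppose $\mathcal C_\pi$ occurs, and let $v$ be the later endpoint of the $x$-th edge of the segment. If the last $N-x$ coins are set to zero, then $\pi$ has least cost, and hence so does its part from $0$ to $v$. Restoring those coins only raises weights off this part, so this part equals $\gamma(0,v)$. Symmetrically, the rest of $\pi$ equals $\gamma(v,y)$. Therefore $\pi$ is determined by $v$, and at most $(2C_0n+1)^d$ of the events $\mathcal C_\pi$ occur at once. Summing over $\pi$,
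\[
\E\Big[\frac{|(U_t)_x^-|\,|(U_t)_x^+|}{|U_t|};\ \cE_i\Big]\leq(2C_0n+1)^d.
\]
By Markov's inequality and a union bound over $x$, the probability that $\cE_i$ occurs and \eqref{tame} fails is at most $N^{1-H}(2C_0n+1)^d\leq Cn^{-3/2}$.

Call $t$ \emph{regular} if $U_t$ satisfies the hypotheses of Theorem \ref{main1d}. This is a $\cG_t$-measurable property. The density hypothesis is controlled by \eqref{balanced} and Markov's inequality, so
\begin{equation}\label{irregular}
\P(\cE_i,\ t\text{ is not regular})\leq Cn^{-3/2}.
\end{equation}

\smallskip
\emph{Conclusion.} Construct the chains in each segment using independent picks. Let $Y_t$ be the indicator that $p_{[N]}\geq N^{\kappa_0}$ in segment $t$. The chains use only the gaps and the inner bounds, so $Y_t$ is determined by $\cG$ and the coins and picks of segment $t$. With $\mathcal H_t=\sigma(\cG,Y_1,\dots,Y_t)$, Theorem \ref{main1d} therefore gives
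\[
\E(Y_t\mid\mathcal H_{t-1})\geq\tfrac12-\P(t\text{ is not regular}\mid\mathcal H_{t-1})\qquad\text{on }\cE_i.
\]
Apply Chebyshev's inequality to the martingale $\sum_t(Y_t-\E(Y_t\mid\mathcal H_{t-1}))$, and Markov's inequality with \eqref{irregular} to the error terms. This gives
\[
\P\Big(\cE_i,\ \sum_{t=1}^RY_t<R/4\Big)\leq\frac{64}R+Cn^{-3/2}\leq Cn^{-1/2}.
\]

Finally, condition on $\cG_t$, the picks, and the line of $[N]$ in segment $t$. The coins are uniform on this line, and $T(0,y)=T(\gamma)$ changes monotonically along it, by at least $b_0$ at each step. If $Y_t=1$ is possible, the line has at least $N^{\kappa_0}$ points. Hence
\[
\P\Big(\cE_i,\ T(0,y)\in\mathcal W,\ \sum_{t=1}^RY_t\geq R/4\Big)
\leq\frac4R\sum_{t=1}^R\P(\cE_i,\ T(0,y)\in\mathcal W,\ Y_t=1)\leq\frac{4(1+w/b_0)}{N^{\kappa_0}}.
\]
Since $N\geq\sqrt n/4$, the last two displays prove \eqref{goal2}. \qed

\subsection{Proof of Corollary \ref{cor}}

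If the mean is finite, Theorem \ref{fpp} shows that $|T(0,y)-\E T(0,y)|>n^\kappa/2$ with probability tending to one. This gives the variance bound. If the inclusions defining $\chi'$ held for some $\nu<\kappa$, then $T(0,n\mathbf e_1)=\mu n+o(n^\kappa)$ almost surely, contradicting Theorem \ref{fpp}. \qed

\subsection{Proof of Theorem \ref{lpp}}

Apply the same decomposition and tie-breaking to the vertex weights $-X_v$, so that the problem is again one of minimization.

\medskip
\textbf{Part 1.} By \eqref{lppcond}, there are compact intervals $A$ and $A'$, with $A'$ strictly above $A$, such that $\P(X_v\notin A)<\vec p_{c,\mathrm{site}}$ and $\P(X_v\in A')>0$. Call $v$ open if $X_v\notin A$. Let $\vartheta_k$ be the probability that some directed path of $k$ steps from $0$ is open at all its sites after the first. By sharpness of the percolation transition \cite{AB,Me}, $\vartheta_k$ decays exponentially in $k$.

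We use the block argument of \cite[Lemma 4.5]{BC}. Cut the first $k\lfloor n/k\rfloor$ steps of a directed path into pieces of $k$ steps. If the path has fewer than $\lfloor n/k\rfloor/2$ sites with weight in $A$, then at least half of the pieces are open. Summing over the endpoints of the pieces and the set of open pieces bounds the probability that such a path exists by
\[
\big(2(k+1)^d\vartheta_k^{1/2}\big)^{\lfloor n/k\rfloor}.
\]
For a large fixed $k$, this is exponentially small in $n$.

If $X_v\in A$ and the independent copy of $X_v$ lies in $A'$, then \eqref{costly} holds at $v$ for suitable $b_0,b_1$. The geodesic has exactly $n$ steps, so the analogue of $\cE$ satisfies $\P(\cE^c)\leq Ce^{-cn}$.

\medskip
\textbf{Part 2.} Repeat Part 2 of the proof of Theorem \ref{fpp} with vertices in place of edges. A detour is now a directed path of at least two steps between vertices of $\pi$, whose intermediate vertices avoid $\pi$. It is compared with the intermediate vertices of the corresponding subpath, which again meet a segment in an interval.

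In the proof of tameness, take $v$ to be the $x$-th vertex of the segment. Coins after $v$ do not affect paths from $0$ to $v$, and coins up to $v$ do not affect the comparison of paths from $v$ to $y$. So $\mathcal C_\pi$ again implies that $\pi$ is determined by $v$. The rest is unchanged, and \eqref{goal} with $w=n^{\kappa_0/4}$ proves the theorem. \qed

\end{document}
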